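\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bk}{\Bbbk}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\scB}{\mathscr{B}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Wf}{W_{\mathrm f}}
\newcommand{\bF}{\bar F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
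\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Tilting characters for quantum groups]{Whittaker coinvariants and tilting characters for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the characters of the indecomposable tilting modules for Lusztig's quantum group, in every type and every block, at every root of unity and over every field. The answer is given by a multiplicative version of the Braden--MacPherson algorithm. In good characteristic $\ell$ it takes the form, in terms of the $\ell$-canonical basis, found by Riche and Williamson for algebraic groups. We show that this second formula can fail in bad characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tilting modules for quantum groups}

Let $\mathfrak g$ be a complex simple Lie algebra, $\bk$ a field of characteristic $\ell\ge0$, and $\zeta\in\bk^\times$ a root of unity. Let $U_\zeta$ be the corresponding specialization of Lusztig's quantum group. Its finite-dimensional modules of type $1$ form a highest weight category, with Weyl modules $\Delta(\lambda)$, dual Weyl modules $\nabla(\lambda)$ and indecomposable tilting modules $\sT(\lambda)$. A basic problem is to compute the characters of the $\sT(\lambda)$.

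For $\ell=0$, Soergel \cite{So} expressed them through antispherical Kazhdan--Lusztig polynomials, using the Kazhdan--Lusztig equivalence. For $\zeta=1$ one is dealing with an algebraic group, and the answer involves antispherical $\ell$-Kazhdan--Lusztig polynomials. This was conjectured in \cite{RW1}, proved for $\ell$ larger than the Coxeter number in \cite{AMRW}, and proved for all $\ell$ and all blocks by Riche and Williamson \cite{RW2}. In the mixed case, where $\ell>0$ and $\zeta^2\neq1$, type $A$ was settled by Elias and Losev \cite{EL}. To our knowledge no general formula was available in the other types.

\subsection{Overview}

We solve the problem for all triples $(\mathfrak g,\bk,\zeta)$. One would expect the formula of \cite{RW2} to carry over, with the affine Weyl group dilated by the order of $\zeta^2$ instead of by $\ell$. We prove that it does when $\ell$ is good, and that it does not in general. The formula which always holds is obtained by replacing each affine root $\gamma$ by $e^\gamma-1$, as one does in passing from equivariant cohomology to equivariant $K$-theory.

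\subsection{The affine Weyl group}

Let $\Phi\supset\Phi^+$ be the roots and positive roots, $X$ the weight lattice, $\Wf$ the Weyl group, $\rho$ the half-sum of $\Phi^+$, and $X^{++}$ the set of strictly dominant weights. Short roots have squared length $2$, and $d_\beta=(\beta,\beta)/2$. Let $e_\beta$ be the order of $\zeta^{2d_\beta}$. By a \emph{hyperplane} we mean one of
\[
H_{\beta,m}=\{p\in X_{\mathbb R}:\la p,\beta^\vee\ra=m\}\qquad(\beta\in\Phi^+,\ m\in e_\beta\Z).
\]
The reflections $s_H$ (also written $s_{\beta,m}$) generate the affine Weyl group $W$ of the root system $\{\beta^\vee/e_\beta\}$. Let $\ba$ be the dominant alcove with $0\in\overline\ba$. It determines the simple reflections, and we identify $w\in W$ with the alcove $w\ba$. We use the unshifted action of $W$, and subtract $\rho$ from highest weights.

\subsection{The multiplicative Braden--MacPherson algorithm}\label{ss:BM}

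Put $\Lambda=X$, except in type $A_r$, where $\Lambda=\Z^{r+1}$ is the weight lattice of $\mathrm{GL}_{r+1}$. Let $R$ be the completion of the group algebra $\bk[v^{\pm1}][t^\varpi:\varpi\in\Lambda]$ at the point $v=\zeta$, $t^\varpi=1$. The \emph{label} of $H=H_{\beta,m}$ is
\[
a_H=t^\beta v^{2d_\beta m}-1\in R .
\]

Fix $\lambda\in X\cap\overline\ba$ and put $\Omega=W\lambda$. Join $\mu\neq\mu'$ in $\Omega$ by an edge with label $a_{\mu\mu'}=a_H$ if $\mu'=s_H\mu$. Choose a total order $\prec$ on $\Omega$, with finite initial segments, such that $\mu\prec s_H\mu$ whenever $H$ separates $s_H\mu$ from $\ba$. For instance, order by the distance to a generic point $\bc\in\ba$.

For $\nu\in\Omega$ we define free $R$-modules $\scB(\nu)^\mu$ and submodules $\scB(\nu)^{\succeq\mu}\subset\bigoplus_{\mu'\succeq\mu}\scB(\nu)^{\mu'}$ by descending induction on $\mu$, following \cite{BM}. Both are $0$ for $\mu\succ\nu$, and both are $R$ for $\mu=\nu$. For $\mu\prec\nu$, let $\scB(\nu)^{\partial\mu}$ be the image of the map
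\[
\scB(\nu)^{\succ\mu}\to\bigoplus_{\mu'\succ\mu\text{ joined to }\mu}\scB(\nu)^{\mu'}/a_{\mu\mu'}\scB(\nu)^{\mu'} .
\]
Let $\scB(\nu)^\mu\to\scB(\nu)^{\partial\mu}$ be a minimal free cover, and let $\scB(\nu)^{\succeq\mu}$ be the fibre product of $\scB(\nu)^\mu$ and $\scB(\nu)^{\succ\mu}$ over $\scB(\nu)^{\partial\mu}$. We write $\scB(\nu)$ for $\scB(\nu)^{\succeq\lambda}$, and set
\[
b_{\mu,\nu}=\operatorname{rank}_R\scB(\nu)^\mu .
\]

\subsection{Main theorems}

\begin{thm}\label{thm:A}
Let $\mathfrak g$, $\bk$ and $\zeta$ be arbitrary, and let $\nu\in\Omega\cap X^{++}$. Every Weyl factor of $\sT(\nu-\rho)$ has the form $\Delta(\mu-\rho)$ with $\mu\in\Omega\cap X^{++}$, and
\[
\bigl(\sT(\nu-\rho):\Delta(\mu-\rho)\bigr)=\sum_{w\in\Wf}(-1)^{|w|}\,b_{w\mu,\nu}.
\]
\end{thm}

Here $|w|$ is the length of $w$. More precisely, Theorem~\ref{thm:full} provides a full functor sending $\scB(\nu)$ to $\sT(\nu-\rho)$ if $\nu\in X^{++}$, and to $0$ otherwise.

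Let $W_\lambda$ be the stabilizer of $\lambda$, and $W^{(\lambda)}$ the set of $x\in W$ which are maximal in $xW_\lambda$ and minimal in $\Wf x$. Then $x\mapsto x\lambda$ is a bijection $W^{(\lambda)}\to\Omega\cap X^{++}$. Let ${}^\ell n_{y,x}$ be the antispherical $\ell$-Kazhdan--Lusztig polynomials for the affine flag variety of a group $\mathbf H$ with root system $\{\beta^\vee/e_\beta\}$. When all $e_\beta$ are equal, $\mathbf H$ is of Langlands dual type and these are the polynomials of \cite{RW2}.

\begin{thm}\label{thm:B}
Assume that $\ell$ is zero or good for $\Phi$. Then for every root of unity $\zeta$, every $\lambda\in X\cap\overline\ba$ and every $x\in W^{(\lambda)}$,
\[
\ch\sT(x\lambda-\rho)=\sum_{y\in W^{(\lambda)}}{}^\ell n_{y,x}(1)\cdot\ch\Delta(y\lambda-\rho).
\]
\end{thm}

The assumption on $\ell$ cannot be removed.

\begin{thm}\label{thm:C}
Let $\mathfrak g=\mathfrak{sp}_6$ and $\ell=2$, and let $\zeta$ have odd order $e\ge3$. In the usual coordinates on $X=\Z^3$,
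\[
\bigl(\sT(3e-2,\,2e-3,\,e-2):\Delta(3e-4,\,2e-3,\,e-2)\bigr)=2 .
\]
The corresponding value ${}^2n_{y,x}(1)$ is $1$. If the affine Cartan matrix is transposed, it is $3$.
\end{thm}

\begin{rmk}
For $\zeta=1$ our group $W$ is not dilated. In that case Theorem~\ref{thm:A} is a different formula from the $\ell$-dilated one of \cite{RW2}, which we neither use nor reprove. We do not determine all the bad primes for which Theorem~\ref{thm:B} fails.
\end{rmk}

\subsection{Method and earlier work}

We work with the mixed quantum group of Gaitsgory \cite{Ga}, deformed over $R$. Since $v$ is deformed as well, the labels are pairwise coprime in every characteristic. Whittaker coinvariants identify certain modules with a Verma flag with lattices on the graph of \S\ref{ss:BM} (Section~\ref{sec:mixed}). We then induce to $U_\zeta$. A computation in rank one shows that induction kills the lattices attached to the walls of the dominant chamber (Section~\ref{sec:ind}), and the theorems follow (Section~\ref{sec:appl}). No translation functors between blocks of $U_\zeta$ are used, which is why small orders and singular blocks cause no difficulty.

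The closest earlier work on the method is that of Losev \cite{Lo}. Over $\mathbb C$ and at roots of unity of odd order, he uses Whittaker coinvariants to relate the deformed category $\mathcal O$ of the mixed quantum group to the affine Hecke category, and he anticipates variants in positive characteristic. See also \cite{Si,Vu}. Arguing in codimension one goes back to \cite{AJS}, and its moment graph form to Fiebig \cite{Fi}. Section~\ref{sec:lat} adapts arguments of Soergel and Fiebig to the $K$-theoretic setting of \cite{KK}. A link between quantum groups and $K$-theory of affine Grassmannians was conjectured in \cite{CK}; we do not prove that conjecture. The comparison of multiplicative and additive objects in good characteristic follows an idea used in \cite{AR,BR}.

\subsection{Notation}

We write $\bK$ for the fraction field of $R$, $\bA=\Z[v^{\pm1}]$, $N=|\Phi^+|$, and $w_0$ for the longest element of $\Wf$. The letter $\fp$ always denotes a height one prime of $R$. We often use that a free $R$-module is the intersection of its localizations at these primes. The symbol $v^?$ stands for a power of $v$ whose value is irrelevant.

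\section{Lattices on moment graphs}\label{sec:lat}

\subsection{The coefficient ring}

The group $W$ acts on $\Lambda\oplus\Z\delta$, fixing $\delta$, by
\[
s_{\beta,m}(\varpi)=\varpi-\la\varpi,\beta^\vee\ra(\beta+d_\beta m\delta).
\]
Putting $t^\delta=v^2$, we get an action on $R$ which fixes $v$. This section uses only the following two properties.
\begin{enumerate}
\item[(R1)] $R$ is a regular local ring with residue field $\bk$. The labels are nonzero and pairwise coprime, and $w(a_H)\in R^\times a_{wH}$.
\item[(R2)] For $r=s_H$ there is $z\in R$ with $R=R^r\oplus R^rz$ and $z-r(z)\in R^\times a_H$.
\end{enumerate}
Coprimality holds because the characters $\beta+d_\beta m\delta$ are pairwise linearly independent. In (R2) one takes $z=t^\varpi$ with $\la\varpi,\beta^\vee\ra=1$, and uses that $a_H$ divides $f-r(f)$ for all $f\in R$.

\subsection{Lattices and flags}

Consider either $\Omega$ or $W$ as a graph, with edges $\{x,s_Hx\}$ labelled by $a_H$. A \emph{lattice} is a finitely generated $R$-submodule $L$ spanning a finite-dimensional $\bK$-vector space $\bigoplus_xL^x_\bK$ graded by the vertices. Morphisms are graded $\bK$-linear maps preserving the lattices. For a set $I$ of vertices, $L_I$ is the intersection of $L$ with $\bigoplus_{x\in I}L_\bK^x$, and $L^I$ is the projection of $L$ to this space.

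Let $R_x$ be $R$ placed at $x$. For an edge $\{x,y\}$ with label $a$, put
\[
R_{x,y}=\{(f,g)\in R_x\oplus R_y:f\equiv g\bmod a\}.
\]
We call $L$ \emph{tame} if every $L_\fp$ is a direct sum of localizations of lattices $R_x$ and $R_{x,y}$. Tameness passes to $L_I$, to $L^I$, and (by Krull--Schmidt) to direct summands. Note that $(R_{x,y})_\fp$ splits unless $a\in\fp$, and that $\fp$ contains at most one label.

Let $\varphi(p)=\kappa|p|^2+\xi(p)$, with $\kappa\in\mathbb R$ and $\xi$ affine, be a function on $X_{\mathbb R}$ invariant under no $s_H$. Since $\varphi\circ s_H-\varphi$ is affine and vanishes on $H$, its sign at $p$ depends only on the side of $H$ containing $p$. We may therefore orient every edge in the direction of increasing $\varphi$. A total order is \emph{admissible} if every edge points to its later vertex. The \emph{layers} of $L$ for such an order are the modules $L_{\succeq x}/L_{\succ x}\subset L^x_\bK$. We say that $L$ is \emph{$\varphi$-flagged} if it is tame with free layers. A sequence $L'\to L\to L''$ of such lattices is \emph{$\varphi$-exact} if it is short exact on each layer.

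\begin{lem}
These notions do not depend on the admissible order.
\end{lem}

\begin{proof}
On a finite set, two admissible orders differ by successive exchanges of consecutive vertices $x,y$ not joined by an edge. The subquotient of $L$ supported on $\{x,y\}$ is free, and by tameness it splits at each $\fp$. Hence it splits, and the exchange does not alter the layers.
\end{proof}

Regrading along $x\mapsto x\lambda$ gives a functor $\pi$ from lattices on $W$ to lattices on $\Omega$. It preserves $\varphi$-flagged lattices and $\varphi$-exact sequences. Indeed, an admissible order on $\Omega$ lifts to an admissible order on $W$ in which the fibres are intervals.

\subsection{Bott--Samelson bimodules}

A lattice on $W$ is a \emph{bimodule} if it is stable under the right action in which $f\in R$ acts on $L^x_\bK$ by $x(f)$. We write $\star$ for $\otimes_R$, with the product grading. For $r=s_H$ put $B_r=R\otimes_{R^r}R\cong R_{1,r}$. By (R2),
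\begin{equation}\label{eq:conv}
L\star B_r=\{(f,g)\in L\oplus L:f-g\in L\cdot a_H\},
\end{equation}
where the degree $x$ parts of the two copies of $L$ are placed at $x$ and $xr$. There are exact sequences of bimodules
\begin{equation}\label{eq:dots}
0\to R_r\to B_r\xrightarrow{\ \mathsf m\ }R_1\to0,\qquad 0\to R_1\xrightarrow{\ \mathsf u\ }B_r\to R_r\to0 .
\end{equation}
After applying $R_x\star(-)$, the first is $\varphi$-exact if the edge $\{x,xr\}$ points to $xr$, and the second if it points to $x$. A \emph{Bott--Samelson bimodule} is a product $B_{s_1}\star\dots\star B_{s_n}$, with $n\geq0$ and the $s_j$ simple.

\begin{lem}\label{lem:BS}
\begin{enumerate}
\item For $s$ simple, $(-)\star B_s$ preserves $\varphi$-flagged bimodules and $\varphi$-exact sequences of bimodules.
\item Let $B$ be a Bott--Samelson bimodule and suppose $a_H\in\fp$. Then $B_\fp$ is a sum of localizations of lattices $R_{x,s_Hx}$, and of lattices $R_x$ with $x$ on the same side of $H$ as $\ba$.
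\end{enumerate}
\end{lem}

\begin{proof}
If a bimodule $S$ is supported on $\{x,xs\}$, then $R^s$ acts on it from the right through $x$. Hence
\begin{equation}\label{eq:coset}
S\star B_s=S\otimes_RR_{x,xs},
\end{equation}
where on the right $S$ is regarded only as a left $R$-module.

Let $L$ be a tame bimodule. If $\fp$ contains no label, $(L\star B_s)_\fp$ is a sum of lattices of rank one by \eqref{eq:conv}. Suppose $a_H\in\fp$, and let $S$ be an indecomposable summand of $L_\fp$, supported in $\{x,s_Hx\}$. It is stable under the right action. If $xs=s_Hx$, then $S\star B_s$ is a sum of copies of $(R_{x,xs})_\fp$ by \eqref{eq:coset}. Otherwise the label of $s$ acts invertibly on $S$ from the right, so $S\star B_s=S\oplus(S\star R_s)$, and $x,xs$ lie on the same side of $H$. Thus $L\star B_s$ is tame, and (2) follows by induction.

For (1), take a generic point $p$ on the wall of $\ba$ fixed by $s$. Ordering the cosets $\{x,xs\}$ by $\varphi(xp)$ gives an admissible order in which they are intervals. By \eqref{eq:coset}, the layer of $L\star B_s$ at $x$ is naturally isomorphic to the subquotient of $L$ supported on $\{x,xs\}$. This subquotient is free, and depends exactly on $L$.
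\end{proof}

\subsection{Decomposition of Bott--Samelson lattices}

We return to the order $\prec$ of \S\ref{ss:BM}, which is admissible for $|p-\bc|^2$.

\begin{prop}\label{prop:dec}
Let $B$ be a Bott--Samelson bimodule and $P=\pi B$. The modules $P^\mu$, $P^{\succeq\mu}$ and $P_{[\mu]}:=\ker(P^{\succeq\mu}\to P^{\succ\mu})$ are free, and
\[
P\cong\bigoplus_\mu\scB(\mu)^{\oplus n_\mu},\qquad n_\mu=\operatorname{rank}\bigl(P_{[\mu]}\otimes\bk\to P^\mu\otimes\bk\bigr).
\]
Moreover each ring $\End(\scB(\nu))$ is local.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:BS}, $P$ is $\varphi$-flagged for every $\varphi$. For $\varphi=|p-p_0|^2$ with $p_0$ near $\mu$, the first layer is $P^\mu$. For $\varphi=-|p-\bc|^2$ and the opposite of $\prec$, the layers are the $P_{[\mu]}$. This proves freeness.

The module $P^{\succeq\mu}$ is the fibre product of $P^\mu$ and $P^{\succ\mu}$ over $P^\mu/P_{[\mu]}\cong P^{\succ\mu}/J$, where $J=\{f:(0,f)\in P^{\succeq\mu}\}$. We claim that $f\in J$ if and only if $f_{\mu'}\in a_{\mu\mu'}P^{\mu'}$ for all $\mu'\succ\mu$ joined to $\mu$. If $(g,f)\in P^{\succeq\mu}$, the first condition says that $g\in P_{[\mu]}$. So both conditions can be tested at each $\fp$. They are empty unless $\fp$ contains one of the labels $a_{\mu\mu'}$. In that case Lemma~\ref{lem:BS}(2) shows that the summands of $P_\fp$ involving $\mu'$ are copies of $(R_{\mu,\mu'})_\fp$, for which the two conditions agree. The other summands impose no condition. This proves the claim.

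Assume by descending induction that $P^{\succ\mu}\cong\bigoplus_{\nu\succ\mu}(\scB(\nu)^{\succ\mu})^{\oplus n_\nu}$. By the claim, $P^{\succ\mu}/J$ is the corresponding sum of the modules $\scB(\nu)^{\partial\mu}$. The surjection $P^\mu\to P^{\succ\mu}/J$ has kernel $P_{[\mu]}$, so it is the sum of a minimal free cover and the zero map on $R^{n_\mu}$. This gives the induction step.

Finally, suppose an endomorphism of $\scB(\nu)$ is invertible on $\scB(\nu)^\nu=R$. By descending induction and minimality of the covers, it is invertible on every $\scB(\nu)^{\succeq\mu}$. So the non-invertible endomorphisms form an ideal.
\end{proof}

If $B$ comes from a reduced expression of $x$, it is supported on $\{y\le x\}$. The last vertex of $\pi B$ is then $\nu=x\lambda$, so $\scB(\nu)$ is a summand of $\pi B$, and up to isomorphism it is the only indecomposable summand with $\nu$ in its support. In particular it does not depend on $\prec$. If $H_{\beta,m}$ separates $\mu$ from $\ba$, then $s_{\beta,m}\mu$ lies between $\mu$ and $s_\beta\mu$. Hence $\scB(\nu)$ is supported in the convex hull of $\Wf\nu$.

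\begin{lem}\label{lem:bc}
Let $R\to R'$ be a $W$-equivariant surjection onto a domain in which no label vanishes. Then the integers $b_{\mu,\nu}$ depend only on $R'$ with its $W$-action.
\end{lem}

\begin{proof}
Iterating \eqref{eq:conv} embeds $B=B_{s_1}\star\dots\star B_{s_n}$ in $R^{2^n}$, as the span of the vectors
\[
\Bigl(\prod_j(s_1^{\epsilon_1}\cdots s_j^{\epsilon_j})(f_j)\Bigr)_{\epsilon\in\{0,1\}^n},\qquad f_j\in R.
\]
The determinant of this embedding is a product of labels, up to a unit. So the image $P'$ of $P$ in $(R')^{2^n}$ has full rank, and it is determined by $R'$ and its $W$-action. Let $I$ be one of $\{\mu\}$, $\{\succeq\mu\}$, $\{\succ\mu\}$. Then $P^I\otimes R'\to(P')^I$ is a surjection from a free module to a module of the same rank, hence is bijective. Thus each $n_\mu$ is determined by $P'$. These numbers and the ranks of the $P^\mu$ determine the $b_{\mu,\nu}$ recursively.
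\end{proof}

\section{Modules over the mixed quantum group}\label{sec:mixed}

\subsection{Definitions}

We follow the conventions of \cite{Ja} for the quantum group $U$ over $\Q(v)$, with generators $E_i,F_i,K_i^{\pm1}$, and for the pairing between $U^-$ and $U^+$. Let $U_\bA$ be Lusztig's form, and let $\sA\subset U^-$ be the lattice dual to $U^+_\bA$. It is a subalgebra of $U_\bA^-$. By the orthogonality of PBW bases \cite[8.29--8.30]{Ja} and their integrality \cite{Lu}, any reduced expression of $w_0$ gives a basis of $\sA$ consisting of ordered monomials in the elements $\bF_\beta=(v^{d_\beta}-v^{-d_\beta})F_\beta$. In particular $\sA$ is free over $\bA[\bF_i]$ on either side.

The \emph{mixed quantum group} is generated by $\sA$, the $K_i^{\pm1}$ and $U^+_\bA$. We use its version $\bU$ over $\bA[t_1,\dots,t_r]$ in which
\[
[E_i,\bF_j]=\delta_{ij}(t_iK_i-K_i^{-1}).
\]
It is obtained by adjoining central elements $t_i^{1/2}$ and rescaling $K_i$ by $t_i^{-1/2}$ and $F_i$ by $t_i^{1/2}$. Iterating \cite[6.17]{Ja} gives, for homogeneous $y\in\sA$,
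\begin{equation}\label{eq:str}
E_i^{(n)}y=\sum_{a+b+c=n}\pm v^?\,t_i^a\,\bigl(r_i^{(a)}r_i'^{(b)}y\bigr)K_i^{a-b}E_i^{(c)} .
\end{equation}
Here $r_i^{(a)}$ and $r_i'^{(b)}$ are the transposes of multiplication by $E_i^{(a)}$ and $E_i^{(b)}$ on the two sides of $U_\bA^+$. So $\bU$ has a triangular decomposition.

Modules are $X$-graded and locally finite over $U^+_\bA$, and $K_i$ acts in weight $\mu$ by $v^{(\mu,\alpha_i)}$. For an $\bA[t_1,\dots,t_r]$-algebra $S$, let $M_S(\nu)=\sA_S\one_\nu$ be the Verma module of highest weight $\nu-\rho$. We take $t_i=t^{\alpha_i}$ in $R$, and $t_i=1$, $v=\zeta$ in $\bk$. Integrable $U_\zeta$-modules are then $\bU_\bk$-modules. A weight vector is \emph{singular} if it is killed by all $E_i^{(n)}$ with $n>0$.

\begin{lem}\label{lem:generic}
The modules $M_\bK(\nu)$ are simple, and there are no extensions between them.
\end{lem}

\begin{proof}
Taking the coefficient of $\one_\nu$ in $xm$, for $x\in U^+$, maps $M(\nu)$ to the graded dual of $U^+$. By \eqref{eq:str}, the matrix of this map in each weight is polynomial in the $t_i$, and its value at $t_i=0$ is invertible over $\bA$. So the map is bijective over $\bK$. Thus $M_\bK(\nu)$ has a single line of singular vectors, and it is injective among graded locally finite $U^+_\bK$-modules. Both claims follow by Frobenius reciprocity.
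\end{proof}

Let $\mathscr T$ be the quantum torus over $\bA$ with generators $x_i^{\pm1}$ and relations $x_ix_j=v^{(\alpha_i,\alpha_j)}x_jx_i$ for $i<j$. The $x_i$ satisfy the quantum Serre relations, so $\bF_i\mapsto x_i$ defines a homomorphism over $\Q(v)$, due to Feigin (see \cite{Be}). It sends $y$ of weight $-\sum a_i\alpha_i$ to $\psi(y)x_1^{a_1}\cdots x_r^{a_r}$. Up to $\pm v^?$, the scalar $\psi(y)$ is the pairing of $y$ with the product of the $E_i^{(a_i)}$ in a suitable order. Hence $\sA$ maps to $\mathscr T$. We have $\psi(\bF_i)=1$ and $\psi(yy')=v^?\psi(y)\psi(y')$.

\subsection{The Whittaker functional on singular vectors}

\begin{lem}\label{lem:int}
Suppose that $c=\la\nu,\alpha_i^\vee\ra$ satisfies $1\le c\le e_{\alpha_i}$. Then $M_\bk(\nu)/\sA_\bk\bF_i^c\one_\nu$ has no nonzero singular vector of weight $\mu$ with $\la\mu,\alpha_i^\vee\ra<0$.
\end{lem}

\begin{proof}
For $y\in U^-$ of weight $-\gamma$ put $D(y)=F_iy-v^{(\gamma,\alpha_i)}yF_i$. By \cite[6.15, 6.17]{Ja} we have $(Dy,x)=-v^{(\gamma,\alpha_i)}(y,F_i\cdot x)$, where $F_i\cdot x$ is the action on the Verma module $U^+$ of lowest weight $0$. This action preserves $U_\bA^+$ together with its divided powers. So $D^{(j)}=D^j/[j]_i!$ preserves $\sA$. The quantum binomial formula gives
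\[
F_i^{(n)}y=\sum_jv^?D^{(j)}(y)F_i^{(n-j)} .
\]

Let $O$ be the localization of $\bA$ at the kernel of $\bA\to\bk$. For $b<c$ we have $F_i^{(b)}\in O\bF_i^b$, because $b<e_{\alpha_i}$. Consider the parabolic Verma module $U^-\one_\nu/U^-F_i^c\one_\nu$ over $\Q(v)$, with all $t_j=1$. The element $F_i$ is locally nilpotent on it. By the formula above, its lattice $\sA_O/\sA_O\bF_i^c$ is stable under all $F_i^{(n)}$. The module in the statement is therefore integrable for the rank one Lusztig algebra. In such a module, a nonzero weight vector killed by all $E_i^{(n)}$ has nonnegative weight.
\end{proof}

The next proof is a version of the classical induction used to embed Verma modules.

\begin{prop}\label{prop:W}
If $y\in\sA_\bk$ is nonzero and homogeneous, and $y\one_\nu\in M_\bk(\nu)$ is singular, then $\psi(y)\ne0$.
\end{prop}

\begin{proof}
Let $-\gamma$ be the weight of $y$. We use induction on the height of $\gamma$, for all $\nu$ at once. The case $\gamma=0$ is clear. Otherwise choose $i$ with $\la\gamma,\alpha_i^\vee\ra>0$. Let $\omega_i$ be the fundamental weight. By \eqref{eq:str}, adding $e_{\alpha_i}\omega_i$ to $\nu$ changes the operators $E_i^{(n)}$ only by signs. So we may assume that $c=\la\nu,\alpha_i^\vee\ra$ lies in $[1,e_{\alpha_i}]$.

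Put $b=\max(0,c-\la\gamma,\alpha_i^\vee\ra)$, so that $b<c$. The vector $\bF_i^by\one_\nu$ is nonzero. It is singular, since for $b>0$ the weight of $y\one_\nu$ pairs with $\alpha_i^\vee$ to $b-1$. Its own weight pairs negatively with $\alpha_i^\vee$. By Lemma~\ref{lem:int} we get $\bF_i^by=y'\bF_i^c$ with $y'\in\sA_\bk$. Now $\bF_i^c\one_\nu$ generates a copy of $M_\bk(s_i\nu)$, so $y'\one_{s_i\nu}$ is singular. The height has dropped by $c-b$. Hence $\psi(y')\neq0$, and so $\psi(y)\ne0$.
\end{proof}

\subsection{Whittaker coinvariants}

Fix a coset of $\Z\Phi$ in $X$. Let $\scE$ be the category of $\bU_R$-modules with a finite filtration by modules $M_R(\nu)$, with $\nu$ in this coset. For $P\in\scE$, all the weight spaces of $\mathscr T\otimes_\sA P$ in the relevant coset are isomorphic. Fix one weight and call its weight space $\bV(P)$. For a weight vector $p\in P$, let $\psi(p)\in\bV(P)$ be the product of $p$ with the appropriate monomial in the $x_i$.

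The functor $\bV$ is exact, because objects of $\scE$ are free over $\sA_R$. It sends $M_R(\nu)$ to $R$, and we rescale $\psi$ on $M_R(\nu)$ as convenient. By Lemma~\ref{lem:generic}, $P_\bK$ is the sum of its isotypic components, so $\bV(P)$ is a lattice graded by $X$.

For each weight $\mu$ consider the map
\begin{equation}\label{eq:j}
j=(\psi,(E_i^{(n)})):P_\mu\to\bV(P)\oplus\bigoplus_{i,\,n>0}P_{\mu+n\alpha_i}.
\end{equation}
By Proposition~\ref{prop:W} and induction on a Verma flag, $j\otimes\bk$ is injective. So $j$ is a split injection of free $R$-modules.

From now on, \emph{flagged} and \emph{exact} refer to a linear function $\varphi$ which is positive on $\Phi^+$. Edges thus point in the direction of the positive roots; we say that they point \emph{upward}.

\begin{prop}\label{prop:V}
The functor $\bV$ is fully faithful. Every flagged lattice on $\Omega$ is isomorphic to some $\bV(P)$, and exact sequences of flagged lattices come from short exact sequences in $\scE$.
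\end{prop}

\begin{proof}
By Lemma~\ref{lem:generic}, a morphism $f:\bV(P)\to\bV(P')$ comes from a unique map $\tilde f:P_\bK\to P'_\bK$. If $\tilde f$ is integral in all weights above $\mu$, then $j(\tilde fp)$ is integral for $p\in P_\mu$. Since $j$ is split, $\tilde fp\in P'$. This proves full faithfulness.

Next let $\nu\to\nu'=\nu+n\beta$ be an upward edge with label $a$. We claim that there is $\theta\in M_R(\nu')$ of weight $\nu-\rho$ which is singular modulo $a$, with $\psi(\theta)\equiv1\bmod a$. The ring $S=\bA[t_i^{\pm1}]/(a)$ is a domain of characteristic $0$, since $\beta$ is primitive in $\Z\Phi$. By \cite[Proposition~1.9]{DK}, the Shapovalov determinant of $M(\nu')$ in weight $\nu'-\rho-\eta$ is, up to nonzero factors in $\Q(v)[t_i^{\pm1}]^\times$, a product of the elements
\[
t^\gamma v^{2d_\gamma(\la\nu',\gamma^\vee\ra-h)}-1\qquad(\gamma\in\Phi^+,\ h>0,\ h\gamma\le\eta)
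\]
with positive exponents. Only the factor $(\gamma,h)=(\beta,n)$ vanishes in $S$. So over the fraction field of $S$ there is a nonzero singular vector $\theta$ of weight $\nu-\rho$. Over the localization of $S$ at the kernel of $S\to\bk$, the map $j$ is split injective by Proposition~\ref{prop:W}. We can therefore arrange that $\psi(\theta)=1$, and then $\theta$ is defined over this local ring. Mapping it to $R/(a)$ proves the claim.

Now let $L$ be flagged. Choose an admissible order, let $\nu$ be the first vertex of the support, and put $L'=L_{\succ\nu}$. By induction $L'=\bV(P')$. Lift a basis $(f_k)$ of the layer at $\nu$ to elements $(f_k,y_k)\in L$, with $y_k\in L'_\bK$. For each $k$ we seek $p_k\in P'_\bK$ of weight $\nu-\rho$ such that $j(p_k)-(y_k,0)$ is integral. Since $j$ has free cokernel, it suffices to find such a vector over each $R_\fp$.

By tameness, either $y_k\in L'_\fp$, and we take $0$, or $y_k\equiv y'/a$ modulo $L'_\fp$. In the second case $a\in\fp$ is the label of an upward edge $\nu\to\nu'$, and $y'\in L'_\fp$ is supported at $\nu'$. By full faithfulness there is a map $g:M_{R_\fp}(\nu')\to P'_\fp$ with $\bV(g)(1)=y'$. The vector $g(\theta)/a$ is then a solution.

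Let $P$ be the sum of $P'$ and the modules $\sA_R(\one_\nu\otimes f_k+p_k)$, inside $(M_\bK(\nu)\otimes L^\nu_\bK)\oplus P'_\bK$. It is stable under $\bU_R$, the quotient $P/P'$ is a sum of copies of $M_R(\nu)$, and $\bV(P)\cong L$.

By construction, the filtration of $P$ cut out by the isotypic components has subquotients $M_R(\mu)\otimes_R(L_{\succeq\mu}/L_{\succ\mu})$. Morphisms respect this filtration, which gives the last assertion.
\end{proof}

\section{Induction to Lusztig's quantum group}\label{sec:ind}

\subsection{The functors $\Gamma_i$}

Let $\bk[G]$ be the quantum coordinate algebra of $U_\zeta$. One of its two regular actions makes it a $\bU_\bk$-module. For $P\in\scE$ set
\[
\Gamma_i(P)=\Ext^i_{\bU_\bk}(P\otimes_R\bk,\bk[G])^*,
\]
where $\Ext$ is taken in the category of graded modules which are locally finite over $U^+_\bA$. The other regular action makes $\Gamma_i(P)$ a $U_\zeta$-module. Short exact sequences in $\scE$ give natural long exact sequences.

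Let $Z$ be a graded $U^+_R$-module, free of finite rank over $R$, and let $\sI(Z)=\sA_R\otimes_RZ$ be the induced $\bU_R$-module. Since this induction is exact, $\Gamma_i(\sI(Z))^*$ is $\Ext^i(Z_\bk,\bk[G])$ computed over the positive Borel subalgebra. This is the $i$-th derived functor of the induction of \cite{APW}, applied to $Z_\bk^*$. We use the following standard properties, valid for all $\bk$ and $\zeta$; see \cite{An}, and \cite{RH,Wo} for Kempf's vanishing theorem.
\begin{enumerate}
\item[(I1)] The modules $\Gamma_i(M_R(\nu))$ are finite-dimensional and vanish for $i>N$. Their Euler characteristic is $\chi(\nu)=\sum_{w\in\Wf}(-1)^{|w|}e^{w\nu}\big/\sum_{w\in\Wf}(-1)^{|w|}e^{w\rho}$.
\item[(I2)] (Kempf vanishing, Serre duality.) For $\nu\in X^{++}$ we have $\Gamma_0(M_R(\nu))=\Delta(\nu-\rho)$ and $\Gamma_N(M_R(w_0\nu))=\nabla(\nu-\rho)$. The other $\Gamma_i$ vanish on these two modules.
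\item[(I3)] Let $\alpha$ be simple with $\la\nu,\alpha^\vee\ra=0$. If $Z$ is the tensor product of a finite rank module for the minimal parabolic subalgebra of $\alpha$ with the character $\nu-\rho$, then $\Gamma_i(\sI(Z))=0$ for all $i$.
\end{enumerate}

By Proposition~\ref{prop:V} we may evaluate $\Gamma_i$ on flagged lattices on $\Omega$. For a flagged bimodule $L$ we write $\Gamma_i(L)$ for $\Gamma_i(\pi L)$. We call $L$ \emph{acyclic} if all $\Gamma_i(L)$ vanish.

\subsection{A computation in rank one}

Fix a simple root $\alpha=\alpha_i$, and put $q=v^{d_\alpha}$, $t=t^\alpha$, $e=e_\alpha$ and $\varepsilon=q-q^{-1}$. A \emph{string} is a coset of $\Z\alpha$ in $X$. We index its elements $\nu$ by $m=\la\nu,\alpha^\vee\ra$. For a $\Z$-graded lattice $L$, with grading operator $m$, set
\[
\Theta L=\{(f+tq^mg,\ f+q^{-m}g):f,g\in L\}.
\]
Here the degree $m$ parts of the two coordinates are placed in degrees $m+1$ and $m-1$ respectively. Let $\sS$ be the two-dimensional module for the minimal parabolic subalgebra, with basis $w_+,w_-$ of weights $\omega_i,\omega_i-\alpha$, such that $E_iw_-=w_+$ and $F_iw_+=w_-$.

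\begin{lem}\label{lem:theta}
If the weights of $Z$ lie in a single string, then $\bV\sI(\sS\otimes Z)\cong\Theta\bV\sI(Z)$.
\end{lem}

\begin{proof}
Drop the index $i$. Let $P$ be the sum of the weight spaces of $\sI(Z)$ in that string, and $P_n$ its part of $\alpha^\vee$-weight $n$. Then $\sI(Z)=\sA\otimes_{\bA[\bF]}P$. So $L=\bV\sI(Z)$ is the direct limit of the $P_n$ along $\bF$, and equals $P_n$ for $n\ll0$. Its grading is the eigenspace decomposition of the Casimir element
\[
C=\varepsilon\bF E+tqK+q^{-1}K^{-1},
\]
which acts in degree $m$ by $c_m=tq^m+q^{-m}$.

By the tensor identity, the analogue of $P$ for $\sS\otimes Z$ is $\sS\otimes P$. On it $E$ acts by $E\otimes1+K\otimes E$, and $\bF$ acts by $\bF\otimes K^{-1}+1\otimes\bF$. For $n\ll0$, identify its weight space $(w_+\otimes P_{n-1})\oplus(w_-\otimes P_{n+1})$ with $L\oplus L$. We have $\bF w_+=\varepsilon w_-$, and $\varepsilon\bF E=C-c_{h+1}$ on $P_h$. It follows that the Casimir element acts on $L\oplus L$ by
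\[
\begin{pmatrix}q(C-c_n)+c_{n+1}&\varepsilon\\ \varepsilon q^{-n}(C-c_n)&\varepsilon^2q^{-n-1}+q^{-1}(C-c_{n+2})+c_{n+1}\end{pmatrix}.
\]
This matrix equals $q^{-1}C+\varepsilon\,\Xi$, where
\[
\Xi=\begin{pmatrix}C-q^{-n}&1\\ q^{-n}(C-c_n)&q^{-n}\end{pmatrix}.
\]
The matrix $\Xi$ has trace $C$ and determinant $t$. Over the degree $m$ part of $L$ its eigenvalues are therefore $tq^m$ and $q^{-m}$, and the corresponding eigenvalues of the Casimir element are $c_{m+1}$ and $c_{m-1}$. Finally $L\oplus L=(0\oplus L)\oplus\Xi(0\oplus L)$. Projecting to the two eigenspaces gives $\Theta L$.
\end{proof}

Call a $\Z$-graded lattice \emph{null} if it is a direct summand of a sum of lattices $\Theta^nR_0$, where $R_0$ is $R$ in degree $0$. This class is stable under $\Theta$. By Lemma~\ref{lem:theta}, the lattice $\Theta^nR_0$ placed on any string of the correct parity is $\bV\sI(Z)$, where $Z$ is the tensor product of $\sS^{\otimes n}$ with a character as in (I3). By full faithfulness, all $\Gamma_i$ vanish on a flagged lattice which is supported on a string and null.

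\subsection{Vanishing along the walls}

\begin{prop}\label{prop:van}
Let $x\in W$ and let $s$ be a simple reflection with $xs=s_{\alpha,0}\,x$, where $\alpha$ is a simple root. Then $R_x\star B_s\star B$ is acyclic for every Bott--Samelson bimodule $B$.
\end{prop}

\begin{proof}
Let $W_\alpha$ be generated by $r_0=s_{\alpha,0}$ and $r_1=s_{\alpha,e}$. It acts on $\Z$, with $r_0(m)=-m$ and $r_1(m)=2e-m$. For a bimodule $Y$ supported on $W_\alpha$ and an integer $0\le c\le e$, let $\pi_cY$ be $Y$ regraded along $w\mapsto w(c)$. We first show that
\begin{equation}\label{eq:transl}
\Theta\pi_cY\cong\begin{cases}\pi_{c+1}Y\oplus\pi_{c-1}Y&\text{if }0<c<e,\\ \pi_1(Y\star B_{r_0})&\text{if }c=0,\\ \pi_{e-1}(Y\star B_{r_1})&\text{if }c=e.\end{cases}
\end{equation}

Choose $\varpi\in\Lambda$ with $\la\varpi,\alpha^\vee\ra=1$. Let $z$ be the operator $f\mapsto t^{\alpha-\varpi}q^c\cdot f\cdot t^\varpi$ on $Y$. Consider its action in degree $w$, and put $m=w(c)$. If $w$ is a translation, $z$ acts by $tq^m$ and $w(c+1)=m+1$. If $w$ is a reflection, $z$ acts by $q^{-m}$ and $w(c+1)=m-1$. Hence
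\[
\Theta\pi_cY=\{(f+zg,\ f+tz^{-1}g):f,g\in Y\},
\]
with the degree $w$ parts placed at $w(c+1)$ and $w(c-1)$. Up to an automorphism of $Y$, the operator $z-tz^{-1}$ is right multiplication by $tq^{2c}-1$. This element is a unit if $0<c<e$, and is the label of $r_0$ or $r_1$ if $c=0$ or $c=e$. Comparing with \eqref{eq:conv} gives \eqref{eq:transl}.

Suppose $\pi_0Y$ is null. Then $\pi_c(Y\star B_{r_0})$ is null for all $c$. For $c=0$ it is $(\pi_0Y)^{\oplus2}$, for $c=1$ it is $\Theta\pi_0Y$, and larger $c$ are reached through the first case of \eqref{eq:transl}. The same argument applies with $\pi_e$ and $r_1$. Let $\mathscr Y$ be the set of products of copies of $B_{r_0}$ and $B_{r_1}$ which begin with $B_{r_0}$. Starting from $\pi_0R_1=R_0$, we conclude that $\pi_cY$ is null for all $Y\in\mathscr Y$ and all $c$.

Now consider flagged bimodules of the form $Y\star R_y$, where $Y\in\mathscr Y$ and $y$ is an alcove in the strip $0<\la\cdot,\alpha^\vee\ra<e$. They are acyclic, because $\pi(Y\star R_y)$ is $\pi_cY$ placed on the string through $y\lambda$, with $c=\la y\lambda,\alpha^\vee\ra$. The bimodule $R_x\star B_s$ has this form, with $Y=B_{r_0}$ and $y\in\{x,xs\}$.

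Let $s'$ be simple. If $ys'y^{-1}\in W_\alpha$, this reflection is some $r_j$, and $Y\star R_y\star B_{s'}=Y\star B_{r_j}\star R_y$ has the same form. Otherwise $ys'$ lies in the same strip. Take a linear form which vanishes on $\alpha$ and is positive on the other simple roots. It orders the cosets $W_\alpha w$, and so gives an admissible order in which they are intervals. For this order, \eqref{eq:dots} presents $Y\star R_y\star B_{s'}$ as an exact extension of the flagged bimodules $Y\star R_y$ and $Y\star R_{ys'}$, in one order or the other.

By Lemma~\ref{lem:BS}(1) and induction on the length of $B$, the bimodule $R_x\star B_s\star B$ is obtained by exact extensions from bimodules $Y\star R_y$. It is therefore acyclic.
\end{proof}

\section{Applications to tilting modules}\label{sec:appl}

\subsection{Bott--Samelson bimodules give tilting modules}

Let $\scG$ be the class of flagged bimodules $L$ such that $\Gamma_0(L)$ has a Weyl filtration and $\Gamma_i(L)=0$ for $i\ne0$. Let $\scG'$ be the class of those such that $\Gamma_N(L)$ has a good filtration and $\Gamma_i(L)=0$ for $i\neq N$. Both classes are closed under exact extensions.

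\begin{prop}\label{prop:tilt}
Let $B$ be a Bott--Samelson bimodule and $x$ a dominant alcove. Then $R_x\star B\in\scG$ and $R_{w_0x}\star B\in\scG'$. There is an isomorphism
\begin{equation}\label{eq:w0}
\Gamma_0(B)\cong\Gamma_N(R_{w_0}\star B),
\end{equation}
natural with respect to morphisms of bimodules. In particular $\Gamma_0(B)$ is tilting.
\end{prop}

\begin{proof}
We prove the first assertion by induction on the length of $B$. For $B=R_1$ it follows from (I2) and (I3). Let $B=B_s\star B'$. If $xs$ is dominant, $R_x\star B$ is an exact extension of $R_x\star B'$ and $R_{xs}\star B'$. If not, it is acyclic by Proposition~\ref{prop:van}. The same argument applies in the antidominant chamber, whose walls are also the hyperplanes $H_{\alpha,0}$ with $\alpha$ simple.

We show by induction on $w\in\Wf$ that $\Gamma_i(B)\cong\Gamma_{i+|w|}(R_w\star B)$ for all $i\in\Z$, naturally in $B$. Let $s\in\Wf$ be simple with $ws>w$. The edge $\{w,ws\}$ points to $w$, so we have an exact sequence
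\[
0\to R_w\star B\to R_w\star B_s\star B\to R_{ws}\star B\to0 .
\]
By Proposition~\ref{prop:van} with $x=1$, the bimodule $B_s\star B$ is acyclic. By the induction hypothesis applied to $B_s\star B$, so is the middle term. The connecting maps give the induction step.
\end{proof}

\subsection{The tilting character formula}

Let $\scB_\Omega$ be the category of finite direct sums of the lattices $\scB(\nu)$, $\nu\in\Omega$. By Propositions~\ref{prop:dec} and~\ref{prop:tilt}, its objects are flagged, $\Gamma_0$ sends them to tilting modules, and the other $\Gamma_i$ vanish on them. Hence, by (I1),
\begin{equation}\label{eq:ch}
\ch\Gamma_0\scB(\nu)=\sum_{\mu\in\Omega}b_{\mu,\nu}\,\chi(\mu).
\end{equation}
Theorem~\ref{thm:A} follows from \eqref{eq:ch} and the next result.

\begin{thm}\label{thm:full}
The functor $\Gamma_0$ is full on $\scB_\Omega$. It sends $\scB(\nu)$ to $\sT(\nu-\rho)$ if $\nu\in X^{++}$, and to $0$ otherwise.
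\end{thm}

\begin{proof}
If $\nu\notin X^{++}$, then $\nu=x\lambda$ for a non-dominant alcove $x$. Such an $x$ has a reduced expression beginning with a reflection in $\Wf$. So $\Gamma_0\scB(\nu)=0$ by Proposition~\ref{prop:van}.

Let $\nu\in X^{++}$. The support of $\scB(\nu)$ lies in the convex hull of $\Wf\nu$, and contains no $w\nu$ with $w\ne1$, since $w\nu\succ\nu$. By \eqref{eq:ch}, the tilting module $\Gamma_0\scB(\nu)$ has highest weight $\nu-\rho$, with multiplicity one. Choose maps
\[
\Delta(\nu-\rho)\xrightarrow{\iota_\nu}\Gamma_0\scB(\nu)\xrightarrow{p_\nu}\nabla(\nu-\rho)
\]
whose composition preserves fixed highest weight vectors. We claim the following.
\begin{enumerate}
\item[$(*)$] Let $P\in\scB_\Omega$ and $\mu\in\Omega\cap X^{++}$. Every map $\Gamma_0P\to\nabla(\mu-\rho)$ is of the form $p_\mu\circ\Gamma_0(g)$ with $g:P\to\scB(\mu)$. Every map $\Delta(\mu-\rho)\to\Gamma_0P$ is of the form $\Gamma_0(h)\circ\iota_\mu$ with $h:\scB(\mu)\to P$.
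\end{enumerate}

It suffices to treat $P=\scB(\nu)$, and we use induction on $\nu$. We may assume that $\nu\in X^{++}$ and $\nu\ne\mu$, the other cases being clear. Let $x=s_1\cdots s_n$ be a reduced expression of the shortest element with $x\lambda=\nu$, and let $B$ be its Bott--Samelson bimodule. As $\scB(\nu)$ is a summand of $\pi B$, it is enough to prove $(*)$ for $\pi B$. Let $B^{(j)}$ be obtained by omitting $s_j$. The maps in \eqref{eq:dots} give $\mathsf m_j:B\to B^{(j)}$ and $\mathsf u_j:B^{(j)}\to B$. All vertices in the support of $\pi B^{(j)}$ precede $\nu$, so $(*)$ holds for $\pi B^{(j)}$. It remains to show that the two Hom spaces for $B$ are spanned by the images of those for the $B^{(j)}$, under the $\mathsf m_j$ and the $\mathsf u_j$ respectively.

The alcoves $x_j=s_1\cdots s_j$ are dominant, and the edges $x_{j-1}\to x_j$ point upward. Put $B_{>j}=B_{s_{j+1}}\star\dots\star B_{s_n}$, $Y_j=R_{x_j}\star B_{>j}$ and $Z_j=R_{x_{j-1}}\star B_{>j}$. By \eqref{eq:dots} we have exact sequences in $\scG$
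\[
0\to Y_j\to Y_{j-1}\to Z_j\to0,\qquad Y_0=B,\quad Y_n=R_x .
\]
The first $j-1$ such sequences for $B^{(j)}$ give an embedding $Z_j\to B^{(j)}$. The composition $Y_{j-1}\to Z_j\to B^{(j)}$ is the restriction of $\mathsf m_j$. The functor $\sF(L)=\Hom(\Gamma_0L,\nabla(\mu-\rho))$ is exact on $\scG$, so $\sF(B^{(j)})\to\sF(Z_j)$ is onto. Also $\sF(Y_n)=0$, since $\mu\neq\nu$. By descending induction on $j$, the space $\sF(Y_j)$ is spanned by the restrictions of the spaces $\mathsf m_i^*\sF(B^{(i)})$ with $i>j$. The case $j=0$ is the first half of what we need.

For the second half, replace $x_j$ by $w_0x_j$ to define $Y'_j$ and $Z'_j$. The edges now point the other way, so we get exact sequences $0\to Z_j'\to Y'_{j-1}\to Y'_j\to0$ in $\scG'$. We also get quotient maps $R_{w_0}\star B^{(j)}\to Z'_j$, compatible with $\mathsf u_j$. The functor $\sF'(L)=\Hom(\Delta(\mu-\rho),\Gamma_NL)$ is exact on $\scG'$, and $\sF'(Y_n')=0$. The same induction shows that $\sF'(R_{w_0}\star B)$ is spanned by the images of the $\sF'(R_{w_0}\star B^{(j)})$ under the $\mathsf u_j$. Applying \eqref{eq:w0} completes the proof of $(*)$.

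Fullness now follows by the usual cellularity argument (cf.\ \cite{AST}). Let $f:\Gamma_0P\to\Gamma_0P'$ be nonzero, and let $\mu-\rho$ be a maximal weight of its image. On the $(\mu-\rho)$-weight space, $f$ takes values in highest weight vectors, and it kills the vectors coming from higher weights. So on this space it is a sum of rank one maps, each given by an element of $\Hom(\Gamma_0P,\nabla(\mu-\rho))$ and an element of $\Hom(\Delta(\mu-\rho),\Gamma_0P')$. By $(*)$, it agrees there with $\Gamma_0$ of a sum of maps $P\to\scB(\mu)\to P'$. Subtracting this sum removes the weight $\mu-\rho$ from the image and adds only smaller weights. After finitely many steps we reach $0$.

Thus, for $\nu\in X^{++}$, the ring $\End(\Gamma_0\scB(\nu))$ is a nonzero quotient of the local ring $\End(\scB(\nu))$. The tilting module $\Gamma_0\scB(\nu)$ is therefore indecomposable, and it is $\sT(\nu-\rho)$.
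\end{proof}

\subsection{Comparison with the $\ell$-canonical basis}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $O$ be a Cohen ring of $\bk$ if $\ell>0$, and $O=\bk$ if $\ell=0$. Let $R^{\mathrm{add}}$ be the completion of the symmetric algebra $\mathrm{Sym}_O(\Lambda_O\oplus O\delta)$ at its graded maximal ideal, with labels $\beta+d_\beta m\delta$. Since $\ell$ is zero or good, and by our choice of $\Lambda$, every root is nonzero in $\Lambda_\bk$. So (R1) and (R2) hold for $R^{\mathrm{add}}$, and Section~\ref{sec:lat} applies to it. Let $b^{\mathrm{add}}_{\mu,\nu}$ be the resulting ranks.

We first show that $b_{\mu,\nu}=b_{\mu,\nu}^{\mathrm{add}}$. Apply Lemma~\ref{lem:bc} to the quotient $R/(v-\zeta)$, which is the completed group algebra of $\Lambda$ over $\bk$. Apply it also to the quotient $R^{\mathrm{add}}/(\ell,\delta)$, which is the completion of $\mathrm{Sym}(\Lambda_\bk)$. On both rings $W$ acts through $\Wf$, so it suffices to find a $\Wf$-equivariant isomorphism between them.

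Let $\Sigma\subset\Lambda$ be the set $\{\epsilon_i\}$ in type $A$, the set $\{\pm\epsilon_i\}$ in types $B$, $C$, $D$, and the set $\Phi$ in the exceptional types. The form $\sum_{\sigma\in\Sigma}\la\sigma,h\ra\la\sigma,h'\ra$ on $\Lambda_\bk^*$ is nondegenerate. This is clear in the classical types. In types $G_2,F_4,E_6,E_7,E_8$ it is $8,18,24,36,60$ times a form of discriminant $3,4,3,2,1$ respectively, and only bad primes occur in these numbers. The equivariant linear map
\[
\Lambda_\bk\cong\Lambda_\bk^*\to R/(v-\zeta),\qquad h\mapsto\sum_{\sigma\in\Sigma}\la\sigma,h\ra(t^\sigma-1)
\]
therefore induces an isomorphism onto the cotangent space. It extends to the required isomorphism of complete rings.

Take $\mathbf H$ simply connected, or $\mathrm{GL}_{r+1}$ in type $A_r$. The integers $d_\beta$ and $e_\beta$ are units in $O$. So $\Lambda_O\oplus O\delta$ identifies with the character lattice, tensored with $O$, of the maximal torus of $\mathbf H$ times loop rotation. Under this identification the labels are unit multiples of the real affine roots. By \cite[Theorem~1.1]{FW}, when the GKM condition holds over a complete local principal ideal domain, the Braden--MacPherson algorithm computes the stalks of the indecomposable parity complexes. Here the GKM condition holds because the labels are primitive over $O$ and pairwise non-proportional. We apply this to the Schubert varieties in the partial affine flag variety of $\mathbf H$ attached to $W_\lambda$.

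Indecomposable parity complexes remain indecomposable under reduction to $\bk$ \cite{JMW}, and under pullback to the full affine flag variety \cite[Appendix~A]{ACR}. Hence, for $x$ maximal in $xW_\lambda$ and any $y\in W$,
\[
b_{y\lambda,x\lambda}=b^{\mathrm{add}}_{y\lambda,x\lambda}={}^\ell h_{y,x}(1),
\]
where the ${}^\ell h_{y,x}$ are the $\ell$-Kazhdan--Lusztig polynomials. Finally, by \cite[\S1.4]{RW1},
\begin{equation}\label{eq:nh}
{}^\ell n_{y,x}(1)=\sum_{w\in\Wf}(-1)^{|w|}\,{}^\ell h_{wy,x}(1).
\end{equation}
The result now follows from Theorem~\ref{thm:A}.
\end{proof}

\subsection{A counterexample in characteristic $2$}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The roots are $\pm\epsilon_a\pm\epsilon_b$ and $\pm2\epsilon_a$, all $e_\beta$ equal $e$, and $\rho=(3,2,1)$ lies in $\Z\Phi$. Take $\lambda=(1,1,1)$. Then $\Omega$ is the disjoint union of the cubes $\eta'+\{\pm1\}^3$, for $\eta'\in e\Z\Phi$. We have $|\la\sigma,\beta^\vee\ra|\le2<e$ for $\sigma\in\{\pm1\}^3$. So a hyperplane not passing through $\eta'$ has $\eta'$ and its whole cube on one side. We may therefore choose $\prec$ so that the cubes are intervals, ordered by $|\eta'-\bc|$.

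Put $\eta=e\rho$, $p_0=\eta-(1,1,1)$, and $p_a=p_0+2\epsilon_a$ for $a=1,2,3$. We may assume that the cube at $\eta$ begins with $p_0\prec p_3\prec p_2\prec p_1$. The weights in the statement are $p_1-\rho$ and $p_0-\rho$. For $1\neq w\in\Wf$ the vertex $wp_0$ lies in a later cube. By Theorem~\ref{thm:A}, the multiplicity we want is $b_{p_0,p_1}$.

Put $u_a=t^{\epsilon_a}v^{2\eta_a}$, which is congruent to $1$ modulo the maximal ideal. Up to units, the edge $\{p_a,p_b\}$ has label $u_a-u_b$ and the edge $\{p_0,p_a\}$ has label $u_a^2-1$, for $a,b\neq0$. The first two steps of the algorithm give stalks of rank one, and
\[
\scB(p_1)^{\succeq p_3}=R[u]/(f),\qquad f=(u-u_1)(u-u_2)(u-u_3),
\]
where $u$ acts at $p_a$ by $u_a$. Thus $\scB(p_1)^{\partial p_0}$ is the image of the map
\[
R[u]/(f,u^2-1)\to\bigoplus_aR/(u_a^2-1).
\]
The source has projective dimension one over $R$, so its associated primes have height one. They each contain some $u_a^2-1$. At such a prime the differences $u_a-u_b$ are units, and the map is bijective. So the map is injective, and
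\[
b_{p_0,p_1}=\dim_\bk\bk[u]/\bigl((u-1)^3,\,u^2-1\bigr)=2 .
\]

On the other side, let $x,y\in W^{(\lambda)}$ correspond to $p_1,p_0$. By the same support argument, only $w=1$ contributes to \eqref{eq:nh}. Project the partial affine flag variety to the affine Grassmannian. Over the cell indexed by $\eta$, the Schubert variety of $x$ is the product of that cell with the three-dimensional finite Schubert variety whose fixed points are $p_0,\dots,p_3$.

Since $\mathbf H$ has type $B_3$, this finite Schubert variety is a linear $\mathbb P^3$ in the six-dimensional spinor quadric. It is smooth, so ${}^2n_{y,x}(1)=1$. For the transposed Cartan matrix it lies in the Lagrangian Grassmannian of $\mathbb C^6$, and near $p_0$ it is the cone over the Veronese surface. Blowing up the vertex gives a resolution with exceptional fibre $\mathbb P^2$ and normal bundle $\mathcal O(-2)$. The intersection forms vanish modulo $2$. By \cite{JMW}, the direct image of the constant sheaf is the indecomposable parity complex, and its stalk has dimension $3$.
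\end{proof}

\end{document}
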